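\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\d{{\rm d}}\def\e{{\rm e}}\def\vv{\varepsilon}\def\div{{\rm div}\,}

\title{\bf McKean-Vlasov SDEs with Distributional Interactions: Propagation of Chaos and the Sharp Range of Singular Indexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Brownian particles on the torus $\T^d$ whose interaction kernel lies in the negative Sobolev space $W^{-\delta,k}$ and has divergence bounded below. For $k>1$ and $\delta\le\min\{1,2-\frac2k\}$, we prove that the McKean-Vlasov SDE is globally well-posed for bounded initial densities. We also prove propagation of chaos on every finite time interval, however fast the mollification of the kernel is removed. This range is independent of the dimension, and for $d\ge3$ it is exact: for any larger $\delta$, propagation of chaos fails for some divergence-free kernel. The convergence has a polynomial rate when the inequality is strict, and is uniform in time for divergence-free kernels. The case $\delta=0$ gives the large time extension, conjectured by Bresch, Jabin and Soler, of their short time theorem for kernels in $L^k$, $k>1$.
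\end{abstract}

\tableofcontents

\section{Introduction}

Let $d\ge2$ and $\T^d:=\R^d/\mathbb Z^d$. We study the McKean-Vlasov SDE
\begin{equation}\label{E0}
\d X_t=(h*\mathscr L_{X_t})(X_t)\,\d t+\sqrt2\,\d W_t,\qquad t\ge0,
\end{equation}
on $\T^d$, where $W$ is a Brownian motion and $\mathscr L_{X_t}$ is the law of $X_t$. The density $\rho_t$ of this law solves
\begin{equation}\label{FP}
\partial_t\rho=\Delta\rho-\div\big(\rho\,(h*\rho)\big).
\end{equation}
The kernel $h$ is an $\R^d$-valued distribution. For $s\in\R$ and $k\in[1,\infty]$, let $W^{s,k}$ be the space of distributions with
$$\|f\|_{s,k}:=\|(1-\Delta)^{s/2}f\|_{k}<\infty,$$
where $\|\cdot\|_k$ is the $L^k$-norm. We take $h\in W^{-\delta,k}$ with $\delta\ge0$.

Fix an even probability density $\chi\in C_0^\infty(\{|x|<\frac14\})$. For $\vv\in(0,1]$ put $\chi_\vv:=\vv^{-d}\chi(\cdot/\vv)$ and $f^\vv:=f*\chi_\vv$. The particle system associated with \eqref{E0} is
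\begin{equation}\label{PS}
\d X^i_t=\frac1N\sum_{j\ne i}h^\vv(X^i_t-X^j_t)\,\d t+\sqrt2\,\d W^i_t,\qquad 1\le i\le N,
\end{equation}
with independent Brownian motions $W^i$. Its empirical measure is $\mu^N_t:=\frac1N\sum_i\delta_{X_t^i}$. The mollification only serves to define the system. We impose no relation between $\vv$ and $N$, so one may let $\vv\to0$ before $N\to\infty$.

Huang, Ren and Wang \cite{HRW} investigated well-posedness and entropy-cost estimates for \eqref{E0} on $\R^d$. Their kernels lie in a local space $\tilde W^{-\delta,k}$, whose norm is equivalent to $\|\cdot\|_{-\delta,k}$ on periodic distributions. In \cite[Remark 2.2]{HRW} they list propagation of chaos for such kernels as an open problem. Parabolic scaling singles out the subcritical range $\delta+\frac dk<1$. Far outside this range some structure is needed: the attractive Coulomb kernel lies in $L^k$ for $k<\frac d{d-1}$ and can make \eqref{FP} blow up. The usual requirement is a bound on $\div h$.

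Without structural conditions, propagation of chaos is known for $h\in L^k$ with $k>d$, see \cite{HRZ,HZZ}. Jabin and Wang \cite{JW} proved it when both $h$ and $\div h$ are divergences of bounded fields, see \cite{GLM,Wa} for time-uniform and sharp local estimates. Kernels of special form, such as the Biot-Savart and Riesz kernels, are treated in \cite{BJW,CRS,FHM,S}. The duality method of \cite{BDJ,DJ} needs no special form and rests on $L^2$ estimates. The result closest to ours is due to Bresch, Jabin and Soler \cite[Theorem 3]{BJS}. It gives propagation of chaos on $\T^d$ for $h\in L^k$, $k>1$, with $\div h$ bounded below, but only up to a time depending on the kernel and the initial data. They conjectured that their approach could be extended to large times.

In this paper we show that, for kernels with divergence bounded below, the relevant index is
\begin{equation}\label{DK}
\delta_k:=\min\Big\{1,\ 2-\frac2k\Big\}.
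\end{equation}
If $k>1$, propagation of chaos holds for all times when $\delta\le\delta_k$. If $d\ge3$, it fails in general when $\delta>\delta_k$. Along the line $\delta=\delta_k$, the scaling exponent $\delta+\frac dk$ tends to $d$ as $k\downarrow1$, so the admissible kernels go far beyond the subcritical range.

As in \cite{BJS}, we estimate $L^q$-norms of the marginal densities, with $q$ conjugate to $k\wedge2$. The use of the diffusion to absorb the derivative in the hierarchy of marginals goes back to \cite{JPS,L}. Absorbing the gradient of the next marginal by its own dissipation appears in \cite{Wa}. We add two ingredients.

The first is that the dissipation $\|\nabla F^{q/2}\|_2^2$ controls exactly $\frac2q$ derivatives of $F$ in $L^q$. This is the origin of \eqref{DK}.

The second is to kill the system when $\mu_t^N$ leaves a small neighborhood of $\rho_t$. Before that time, the smooth part of the interaction costs a constant which does not depend on the smoothing scale, so the singular remainder can be taken as small as we wish. The marginals of the killed system are then bounded on any given time interval. This allows a short time stability estimate to be iterated, which shows in turn that the killing is unlikely. Stopping or truncating the empirical drift is a familiar device for mollified interactions \cite{LP,ORT}; here it is used inside the hierarchy.

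We use the following notion of solution.

\begin{defn}[Regular solution]
A family of probability densities $(\rho_t)_{t\in[0,T]}$ is a regular solution of \eqref{FP} if
$$\rho\in C([0,T];L^2)\cap L^\infty([0,T]\times\T^d)\cap L^2([0,T];W^{1,2}),\qquad h*\rho\in L^2([0,T];C(\T^d;\R^d)),$$
and \eqref{FP} holds in the sense of distributions. A weak solution of \eqref{E0} is regular if its densities form a regular solution of \eqref{FP}.
\end{defn}

The results are stated in Section 2. Section 3 collects analytic tools, and Section 4 gives the two main estimates for the particle system. The positive and negative results are proved in Sections 5 and 6.

\section{Main results}

\subsection{Propagation of chaos}

Let $\W_1$ be the $L^1$-Wasserstein distance on $\T^d$, and let $F_n(t)$ be the density of $(X_t^1,\dots,X_t^n)$. We make the following assumptions.

\begin{enumerate}
\item[{\bf(A)}] $k\in(1,\infty]$, $\delta\in[0,\delta_k]$ and $h\in W^{-\delta,k}$. There exist $\Lambda\ge0$ and $g\in L^\infty(\T^d;\R^d)$ such that $\div h\ge\div g-\Lambda$ in the sense of distributions.
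\item[{\bf(B)}] $\rho_0$ is a bounded probability density. The initial value of \eqref{PS} is exchangeable and independent of the Brownian motions. For a constant $M\ge1$ independent of $N$, we have $\|F_n(0)\|_\infty\le M^n$ for $1\le n\le N$.
\end{enumerate}
Set
$$\alpha:=N^{-1}+\vv+\E\,\W_1(\mu_0^N,\rho_0).$$
For independent initial values with density $\rho_0$, {\bf(B)} holds and the last term decays polynomially in $N$.

\begin{thm}\label{T1}
Assume {\bf(A)} and {\bf(B)}, and let $T\in(0,\infty)$.
\begin{enumerate}
\item[$(1)$] Equation \eqref{FP} has a unique regular solution $\rho$ starting from $\rho_0$. The SDE \eqref{E0} has a regular weak solution with initial density $\rho_0$, unique in law. Denote its law on $C([0,T];\T^d)$ by $\mathbf P$.
\item[$(2)$] Along any sequence with $\alpha\to0$,
\begin{equation}\label{LLN}
\E\Big[\sup_{t\in[0,T]}\W_1(\mu_t^N,\rho_t)\Big]\to0.
\end{equation}
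Moreover, for every $m\in\mathbb N$, the law of the paths $(X^1,\dots,X^m)$ converges weakly to $\mathbf P^{\otimes m}$, and
\begin{equation}\label{TV}
\|F_m(t)-\rho_t^{\otimes m}\|_1\to0,\qquad t\in(0,T].
\end{equation}
\item[$(3)$] If $\delta<\delta_k$, the expectation in \eqref{LLN} is at most $C\alpha^c$ for some constants $C,c>0$ independent of $N$ and $\vv$.
\item[$(4)$] If $\div h=0$, then $\sup_{t\ge0}\E\,\W_1(\mu_t^N,\rho_t)\to0$ as $\alpha\to0$.
\end{enumerate}
\end{thm}

\begin{rem}
Assumption {\bf(A)} contains the kernels of \cite{JW}, for which one takes $(\delta,k)=(1,2)$, and those of \cite[Theorem 3]{BJS}, for which $\delta=0$. When $k\ge2$, it reduces to $h\in W^{-1,2}$. The main content of the theorem is the range $k<2$ with $d\ge3$, where $h$ need not belong to $W^{-1,2}$. The exponent $c$ in (3) depends on $T$ and is not optimized. For the kernels of \cite{JW}, the known rates are better.

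Since $\vv$ is unrestricted, \eqref{LLN} and (3) pass to every limit in law of \eqref{PS} as $\vv\to0$ with $N$ fixed. For $\delta=0$, such limits exist and are weak solutions of the system with the kernel $h$ itself. Indeed, $h^\vv\to h$ in $L^{k\wedge2}$, while Lemma \ref{L2} below bounds $F_N(t)$ in the dual space uniformly in $\vv$. So the drift is a fixed continuous function up to an error which is uniformly small in $L^1(\d t\times\P)$.
\end{rem}

\subsection{Sharpness of the indexes}

\begin{thm}\label{T2}
Let $k\in[1,\infty]$. Suppose either that $d\ge3$ and $\delta>2-\frac2k$, or that $\delta>1$. Then there exist a divergence-free $h\in W^{-\delta,k}$, a smooth density $\rho_0$ and numbers $\bar\vv_N>0$ with the following properties.
\begin{enumerate}
\item[$(1)$] The SDE \eqref{E0} has a regular weak solution with initial density $\rho_0$, and its law $\mathbf P$ is unique.
\item[$(2)$] For independent initial values with density $\rho_0$ and any choice $\vv=\vv_N\le\bar\vv_N$, the law of $X^1$ does not converge to $\mathbf P$ as $N\to\infty$.
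\end{enumerate}
\end{thm}

Thus, for $d\ge3$ and $k>1$, the conclusion of Theorem \ref{T1}(2) holds for all divergence-free kernels in $W^{-\delta,k}$ if and only if $\delta\le\delta_k$. For $d\ge3$, the only pair of indexes left undecided is $(\delta,k)=(0,1)$. For $d=2$ and $k<2$, the range $\delta_k<\delta\le1$ also remains open.

\begin{exa}[Supercritical rotations]
Let $d\ge3$ and $\beta\in(0,d)$. Let $\phi$ be a bounded measurable function, supported near $0$ and invariant under rotations of the $(x_1,x_2)$-plane. Then
$$h(x):=\phi(x)|x|^{-\beta-1}(-x_2,x_1,0,\dots,0)$$
is divergence-free and lies in $L^k$ for $k<\frac d\beta$, so all assertions of Theorem \ref{T1} apply. If $\phi=1$ near $0$ and $\beta\ge1+\frac d2$, this kernel is not in $W^{-1,2}$. Assumption {\bf(A)} is preserved when one adds a bounded kernel, or the repulsive Coulomb kernel, whose divergence is $\delta_0-1$.
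\end{exa}

\section{Some preparations}

In Sections 3--5 we assume {\bf(A)}, fix $T$, and put
$$p:=k\wedge2,\qquad q:=\frac p{p-1}\in[2,\infty),\qquad\theta:=\frac2q=\delta_k.$$
Then $h\in W^{-\delta,p}\subset W^{-\theta,p}$, and the last space is the dual of $W^{\theta,q}$. Constants $C$ do not depend on $N$, on $\vv$, or on the number $n$ of variables. Their dependence on an auxiliary scale is shown by a subscript.

Let $\bar h:=h-g$. Since $\div\bar h+\Lambda$ is nonnegative, it is a finite measure. The gradient of the Green function is integrable, so
\begin{equation}\label{HH}
h=h_0+h_1+g,\qquad h_1:=\nabla\Delta^{-1}\div\bar h\in L^1,\qquad\div h_0=0.
\end{equation}

A \emph{modulus} is a nondecreasing function $\Omega:(0,\infty)\to(0,\infty)$ with $\Omega(0+)=0$. When $\delta<\theta$, we require in addition that $\Omega(r)\le Cr^c$ on $(0,1]$ for some $C,c>0$. Sums, positive powers and compositions of moduli are moduli, and $\Omega$ may change from line to line. The function
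$$\omega(\eta):=\eta+\sup_{\eta'\le\eta\wedge1}\|h-h^{\eta'}\|_{-\theta,p}$$
is a modulus, because $\|h-h^\eta\|_{-\theta,p}\le C\eta^{\theta-\delta}$ when $\delta<\theta$.

Estimates for fractional powers like the next one are known in various scales of spaces, see for instance \cite{Mi}. We include a proof of the form we need.

\begin{lem}\label{L1}
For every real function $f\in W^{1,2}\cap L^\infty$ on $\T^d$,
$$\|f\|_{\theta,q}^q\le C\big(\|f\|_q^q+\big\|\nabla|f|^{q/2}\big\|_2^2\big).$$
\end{lem}

\begin{proof}
The case $q=2$ is clear, so let $q>2$. Treating $f^+$ and $f^-$ separately, we may assume $f\ge0$. Put $u:=f^{q/2}$. By adding a small constant to $u$ and using lower semicontinuity, we may assume that $u$ is bounded away from $0$. By homogeneity, we may assume $\|u\|_{1,2}=1$. It remains to show that $\|u^\theta\|_{\theta,q}\le C$.

Write $\|v\|_{\rm BMO}$ for the BMO seminorm plus $|\int v|$. We use the interpolation theorem of Fefferman and Stein \cite{FS}, whose proof by the sharp maximal function is the same on $\T^d$. It says that if $\Phi:\{0\le{\rm Re}\,z\le1\}\to L^2$ is bounded, continuous, and analytic in the interior, then
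$$\|\Phi(\theta)\|_{2/\theta}\le C\sup_{t\in\R}\big(\|\Phi({\rm i}t)\|_{\rm BMO}+\|\Phi(1+{\rm i}t)\|_2\big).$$
Take $\Phi(z):=\e^{z^2}(1-\Delta)^{z/2}u^z$.

If $z=1+{\rm i}t$, then $|u^z|=u$ and $|\nabla u^z|=|z||\nabla u|$. So $\|\Phi(z)\|_2\le C(1+|t|)\e^{-t^2}$.

If $z={\rm i}t$, then $|u^z|=1$. The operator $(1-\Delta)^{{\rm i}t/2}$ is a Mikhlin multiplier, and it maps $L^\infty$ to BMO with a norm growing polynomially in $t$. So $\|\Phi(z)\|_{\rm BMO}\le C$.

Since $2/\theta=q$, the lemma follows.
\end{proof}

For a function $u$ on $(\T^d)^n$, let $\nabla_j$ be the gradient in $x_j\in\T^d$, and set
$$D_j(u):=\big\|\nabla_j|u|^{q/2}\big\|_2^2,\qquad D(u):=\sum_{j\le n}D_j(u),\qquad[u]_j:=\big\|\,\|u\|_{W^{\theta,q}(\d x_j)}\big\|_q,$$
where the outer norm in $[u]_j$ is taken in the other variables. Lemma \ref{L1} in the variable $x_j$ gives
\begin{equation}\label{A1}
[u]_j^q\le C\big(\|u\|_q^q+D_j(u)\big).
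\end{equation}

For a kernel $R$, write $R_{ij}:=R(x_i-x_j)$. For a function $u$ of $n+1$ variables and $i\le n$, define
$$K_i^Ru(x_1,\dots,x_n):=\int_{\T^d}R(x_i-y)\,u(x_1,\dots,x_n,y)\,\d y.$$
By duality in $y$ and by Jensen's inequality, respectively,
\begin{equation}\label{A2}
\|K_i^Ru\|_q\le\|R\|_{-\theta,p}\,[u]_{n+1},\qquad\|K_i^Ru\|_q\le\|R\|_\infty\|u\|_q.
\end{equation}
Since $\theta\le1$, multiplication by a $C^1$ function is bounded on $W^{\theta,q}$. Hence, for $i\ne j$ and a vector field $\Psi$,
\begin{equation}\label{A3}
\Big|\int R_{ij}\cdot\Psi\,u\Big|\le C\|R\|_{-\theta,p}\,\big\|\,\|\Psi\|_{C^1(\d x_j)}\big\|_p\,[u]_j.
\end{equation}

The next lemma is the basic energy inequality. Differential inequalities in time are always understood in integrated form between any two times.

\begin{lem}\label{L2}
Let $I$ be a compact time interval and $u$ a bounded function on $I\times(\T^d)^n$. Let $v$ be a vector field which is bounded together with its space derivatives and satisfies $\div v\ge-\Lambda n$. Let $J=(J_i)_{i\le n}\in L^q(I\times(\T^d)^n)$. Assume that $u$ is a solution, or a nonnegative subsolution, of
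$$\partial_tu=\Delta u-\div(vu+J).$$
For a subsolution, this means that the integrated inequality holds between any two times for nonnegative test functions. Then $\nabla u\in L^2(I\times(\T^d)^n)$ and
\begin{equation}\label{EN}
\frac{\d}{\d t}\|u\|_q^q+D(u)\le q^2\Big(\Lambda n\|u\|_q^q+\sum_{i\le n}\int|u|^{q-2}|J_i|^2\Big).
\end{equation}
The same holds with $q$ replaced by any $r\in[2,\infty)$ for which $J\in L^r$.
\end{lem}

\begin{proof}
Let $u^\eta$ be a mollification of $u$ in space. As a function of time, $u^\eta$ is absolutely continuous, minus a nondecreasing function in the case of a subsolution. The chain rule therefore gives
$$\frac{\d}{\d t}\|u^\eta\|_q^q\le q(q-1)\int|u^\eta|^{q-2}\nabla u^\eta\cdot\big((vu+J)^\eta-\nabla u^\eta\big).$$
With the exponent $2$, this bounds $\nabla u^\eta$ in $L^2$. So $\nabla u\in L^2$, and we can let $\eta\to0$ for any exponent.

In the limit, the term with $v$ equals $-(q-1)\int|u|^q\div v$. The term with $\nabla u$ alone equals $-\frac{4(q-1)}qD(u)\le-2D(u)$. The term with $J$ is at most $D(u)+(q-1)^2\int|u|^{q-2}|J|^2$. This proves \eqref{EN}.
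\end{proof}

\begin{lem}\label{L3}
For any bounded density $\rho_0$, equation \eqref{FP} has a unique regular solution. It belongs to $L^q([0,T];W^{\theta,q})$.
\end{lem}

\begin{proof}
Let $\rho^{(\vv)}$ solve \eqref{FP} with the smooth kernel $h^\vv$. Apply Lemma \ref{L2} with $n=1$, $v=\bar h^\vv*\rho^{(\vv)}$ and $J=(g^\vv*\rho^{(\vv)})\rho^{(\vv)}$. We get
$$\frac{\d}{\d t}\|\rho^{(\vv)}\|_r^r+\|\nabla(\rho^{(\vv)})^{r/2}\|_2^2\le Cr^2\|\rho^{(\vv)}\|_r^r,\qquad r\ge2.$$
Since mass is conserved, the Moser-Alikakos iteration \cite{Ali} bounds $\rho^{(\vv)}$ in $L^\infty([0,T]\times\T^d)$ uniformly in $\vv$. So $\rho^{(\vv)}$ is bounded in $L^2_tW^{1,2}$ and, by Lemma \ref{L1}, in $L^q_tW^{\theta,q}$.

It follows that $h^\vv*\rho^{(\vv)}$ is bounded in $L^q_tL^\infty$, and that $\partial_t\rho^{(\vv)}$ is bounded in $L^2_tW^{-1,2}$. By the Aubin-Lions lemma, a subsequence converges strongly in $L^2_{t,x}$ to some $\rho\in C_tL^2$, and the drifts converge weakly to $h*\rho$. Thus $\rho$ solves \eqref{FP}. The bound $\|(h-h^\eta)*\rho_t\|_\infty\le\omega(\eta)\|\rho_t\|_{\theta,q}$ shows that $h*\rho_t$ is continuous for a.e. $t$.

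If $\rho$ and $\tilde\rho$ are regular solutions, then $w:=\rho-\tilde\rho$ satisfies
$$\frac{\d}{\d t}\|w\|_2^2+\|\nabla w\|_2^2\le2\|h*\rho\|_\infty^2\|w\|_2^2+2\|\tilde\rho\|_\infty^2\|h*w\|_2^2.$$
By the Riemann-Lebesgue lemma and $\theta\le1$, the Fourier coefficients of $h$ grow more slowly than the frequency. So the last term is at most $\|\nabla w\|_2^2+C\|w\|_2^2$, and Gronwall's lemma gives $w=0$.
\end{proof}

From now on $\rho$ is this solution. We measure the distance to $\rho$ in the norm $\|\cdot\|_*:=\|\cdot\|_{-d-2,2}$, and put
$$\xi_t:=\|\mu_t^N-\rho_t\|_*.$$
This process is continuous and bounded by a constant. Let $\Gamma\in C^3$ be the even kernel of $(1-\Delta)^{-d-2}$, and let $a:=2d+2$. For a signed measure $\nu$ and $\eta\in(0,1]$,
\begin{equation}\label{B1}
\begin{gathered}
\|\nu\|_*^2=\iint\Gamma(x-y)\nu(\d x)\nu(\d y),\qquad\|\Gamma*\nu\|_{C^2}\le C\|\nu\|_*,\\
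\|\chi_\eta*\nu\|_\infty\le C\eta^{-a}\|\nu\|_*,\qquad\|\chi_\eta\|_{C^1}+\|h^\eta\|_{C^1}\le C\eta^{-a}.
\end{gathered}
\end{equation}
Mollifying Lipschitz test functions gives, for probability measures $\mu$ and $\nu$,
\begin{equation}\label{B2}
C^{-1}\|\mu-\nu\|_*\le\W_1(\mu,\nu)\le C\|\mu-\nu\|_*^{1/(a+1)}.
\end{equation}

\section{Estimates for the particle system}

In this section, $X=(X^i)_{i\le N}$ solves \eqref{PS} from a time $s\in[0,T)$. We assume that $X_s$ has a bounded symmetric density and that, for some $Q\ge1$,
\begin{equation}\label{IN}
\|F_n(s)\|_q^q\le Q^n,\qquad1\le n\le N.
\end{equation}
The drift of \eqref{PS} is smooth, so $F_N$ remains bounded on $[s,T]$. This bound depends on $N$ and $\vv$, and is only used to justify computations.

For a stopping time $\tau\in[s,\infty]$, define the killed marginals $F_n^\tau(t)$ by
$$\int\varphi\,F_n^\tau(t)=\E\big[1_{\{t<\tau\}}\varphi(X^1_t,\dots,X^n_t)\big].$$
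We call $\tau$ \emph{$m$-symmetric} if the law of $(X,\tau)$ is invariant under permutations of the last $N-m$ particles.

\begin{prp}\label{P1}
For any $Q\ge1$ and $m\in\mathbb N$, there exist positive constants $Q_1,t_0,r_0,N_0$ with the following property. Let $N\ge N_0$, assume \eqref{IN}, and let $\tau$ be $m$-symmetric. Suppose that either
\begin{enumerate}
\item[{\rm(i)}] $I=[s,T]$, and $\xi_t\le r_0$ for all $t\in I$ with $t<\tau$; or
\item[{\rm(ii)}] $I=[s,(s+t_0)\wedge T]$.
\end{enumerate}
Then
\begin{equation}\label{AP}
\sup_{t\in I}\|F_n^\tau(t)\|_q^q+\int_ID(F_n^\tau(t))\,\d t\le Q_1^n,\qquad m\le n\le N.
\end{equation}
\end{prp}

\begin{proof}
(a) We first split the drift. Fix $\ell\in(0,1]$, write $f^{\vv,\ell}:=f*\chi_\vv*\chi_\ell$, and put
$$S:=\bar h^\vv-\bar h^{\vv,\ell},\qquad\vartheta_\ell:=\|\bar h-\bar h^\ell\|_{-\theta,p}.$$
Then $\|S\|_{-\theta,p}\le\vartheta_\ell$, and $\vartheta_\ell\to0$ as $\ell\to0$.

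Let $m\le n\le N$ and $i\le n$. Let $\mu$ be the empirical measure of $(x_1,\dots,x_N)$. By \eqref{HH}, the drift of particle $i$ is
$$\frac1N\sum_{j\ne i}h^\vv_{ij}=v_i+\frac1N\sum_{j>n}S_{ij}+e_i,$$
where
\begin{align*}
v_i&:=\frac1N\sum_{j\le n,\,j\ne i}\big(\bar h^\vv-h_0^{\vv,\ell}\big)_{ij}+(h_0^{\vv,\ell}*\rho_t)(x_i),\\
e_i&:=\frac1N\sum_{j\ne i}g^\vv_{ij}+\frac1N\sum_{j>n}(h_1^{\vv,\ell})_{ij}+\big(h_0^{\vv,\ell}*(\mu-\rho_t)\big)(x_i)-\frac{h_0^{\vv,\ell}(0)}N.
\end{align*}
The field $v=(v_i)_{i\le n}$ depends only on $(t,x_1,\dots,x_n)$. Since $\div h_0=0$ and $\div\bar h\ge-\Lambda$, it satisfies $\div v\ge-\Lambda n$.

The second sum in $e_i$ is bounded by
$$(|h_1|^{\vv,\ell}*\mu)(x_i)\le\|h_1\|_1\|\rho_t\|_\infty+C_\ell\|\mu-\rho_t\|_*.$$
Hence, along the particle system,
\begin{equation}\label{EB}
|e_i|\le L_0+C_\ell(\xi_t+N^{-1}),\qquad L_0:=\|g\|_\infty+\|h_1\|_1\sup_{t\le T}\|\rho_t\|_\infty.
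\end{equation}
It is essential that $L_0$ does not depend on $\ell$.

(b) Suppose that $|e_i|\le L$ for all $t\in I$ with $t<\tau$. For a smooth $\varphi\ge0$, the process $1_{\{t<\tau\}}\varphi(X_t^1,\dots,X_t^n)$ can only jump downwards at $\tau$. So It\^o's formula and $m$-symmetry show that $F_n^\tau$ is a bounded nonnegative subsolution in the sense of Lemma \ref{L2}, with
$$J_i=J_i'+\frac{N-n}NK_i^SF_{n+1}^\tau,\qquad|J_i'|\le LF_n^\tau.$$
Here $F_{N+1}^\tau:=0$.

Put $A_n:=\|F_n^\tau\|_q^q$ and $\mathcal D_n:=D(F_n^\tau)$. By $m$-symmetry,
$$D_{n+1}(F_{n+1}^\tau)\le\frac{\mathcal D_{n+1}}{n+1-m}\le\frac mn\mathcal D_{n+1}.$$
So \eqref{A1} and \eqref{A2} give
$$\sum_{i\le n}\|K_i^SF_{n+1}^\tau\|_q^q\le C\vartheta_\ell^q\big(nA_{n+1}+m\mathcal D_{n+1}\big).$$
We insert this in \eqref{EN}, using $y^{q-2}z^2\le y^q+z^q$ for $y,z\ge0$. The result is
\begin{equation}\label{HI}
A_n'+\mathcal D_n\le C_0(1+L^2)nA_n+C_0\vartheta_\ell^q\big(nA_{n+1}+\mathcal D_{n+1}\big),\qquad m\le n\le N,
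\end{equation}
where $C_0$ depends only on $d,q,\Lambda$ and $m$.

(c) We choose the constants in the following order. First put
$$\kappa:=T\big(1+(L_0+1)^2\big),\qquad\lambda_*:=(2Q)^{-1}\e^{-(C_0+1)\kappa}.$$
Next, choose $\ell$ such that $C_0\vartheta_\ell^q\le\lambda_*/2$. Then choose $r_0$ and $N_0$ with $C_\ell(r_0+N_0^{-1})\le1$. In case (i), \eqref{EB} allows us to take $L=L_0+1$. In case (ii), since $\xi$ is bounded, we take for $L$ a constant $L_\ell$ bounding the right-hand side of \eqref{EB}, and set $t_0:=\kappa/(1+L_\ell^2)$.

In both cases $(1+L^2)|I|\le\kappa$. Therefore
$$\lambda(t):=(2Q)^{-1}\e^{-(C_0+1)(1+L^2)(t-s)}\ge\lambda_*,\qquad t\in I.$$
Multiply \eqref{HI} by $\lambda^n$ and sum over $m\le n\le N$. We obtain
$$\frac{\d}{\d t}\sum_n\lambda^nA_n+\sum_n\lambda^n(nA_n+\mathcal D_n)\le\frac12\sum_n\lambda^{n+1}\big((n+1)A_{n+1}+\mathcal D_{n+1}\big).$$
The right-hand side is at most half of the second sum on the left. By \eqref{IN}, the first sum is at most $1$ at time $s$. This proves \eqref{AP} with $Q_1:=3/\lambda_*$.
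\end{proof}

The next result is a stability estimate on a time interval whose length depends only on $Q$.

\begin{prp}\label{P2}
For any $Q\ge1$, there exist $t_*>0$ and a modulus $\Omega$ with the following property. If \eqref{IN} holds and $\xi_s\le\beta$ a.s., then
$$\E\Big[\sup_{t\in[s,(s+t_*)\wedge T]}\xi_t\Big]\le\Omega(\beta+N^{-1}+\vv).$$
\end{prp}

\begin{proof}
Put $\gamma:=\beta+N^{-1}+\vv$. As $\xi$ is bounded, we may assume that $\gamma$ is small. In particular $N\ge N_0\vee3$, with the constants of Proposition \ref{P1} for $m=1$. Let $I:=[s,(s+t_0)\wedge T]$. By case (ii) of that proposition with $\tau=\infty$, together with \eqref{A1} and Lemma \ref{L3},
\begin{equation}\label{C1}
\sup_{t\in I}\|u(t)\|_q+\Big(\int_I[u(t)]_j^q\,\d t\Big)^{1/q}\le C^n,\qquad u\in\{F_n,\rho^{\otimes n}\},\quad j\le n.
\end{equation}

(a) We derive a hierarchy for the differences $G_n:=F_n-\rho^{\otimes n}$. The interaction among the first $n$ particles is small only in a weak sense, so we mollify. Let
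$$\eta:=\gamma^{1/(2a)},\qquad\eta_1:=\eta^{1/(2a)},$$
and let $\Pi$ denote convolution with $\chi_\eta$ in every variable. It contracts $\|\cdot\|_q$ and $[\cdot]_j$. Put $U_n:=\Pi G_n$ for $n\le N$, and $U_{N+1}:=0$. From
\begin{align*}
\partial_tF_n&=\Delta F_n-\sum_{i\le n}\nabla_i\cdot\Big(\frac{N-n}NK_i^{h^\vv}F_{n+1}+\frac1N\sum_{j\le n,\,j\ne i}h^\vv_{ij}F_n\Big),\\
\partial_t\rho^{\otimes n}&=\Delta\rho^{\otimes n}-\sum_{i\le n}\nabla_i\cdot K_i^h\rho^{\otimes(n+1)},
\end{align*}
we obtain
\begin{equation}\label{C2}
\partial_tU_n=\Delta U_n-\sum_{i\le n}\nabla_i\cdot\big(K_i^hU_{n+1}+\mathcal E_{n,i}\big).
\end{equation}
For $n<N$, the error is
$$\mathcal E_{n,i}=(\Pi K_i^h-K_i^h\Pi)G_{n+1}+\Pi K_i^{(1-n/N)h^\vv-h}F_{n+1}+\frac1N\sum_{j\le n,\,j\ne i}\Pi(h^\vv_{ij}F_n).$$
For $n=N$, the first two terms are replaced by $-\Pi K_i^h\rho^{\otimes(N+1)}$.

For a Lipschitz kernel $R$, writing out the two convolutions gives
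$$\|(\Pi K_i^R-K_i^R\Pi)u\|_q\le\eta\|\nabla R\|_\infty\|u\|_q.$$
We use this for $R=h^{\eta_1}$, and \eqref{A2} for $R=h-h^{\eta_1}$. The second term of $\mathcal E_{n,i}$ is estimated by \eqref{A2}. For the third, we apply \eqref{A3} with $\Pi\Psi$ in place of $\Psi$, where $\|\Psi\|_p\le1$. This gives
$$\|\Pi(h^\vv_{ij}F_n)\|_q\le C\eta^{-a}[F_n]_j.$$
Together with \eqref{C1} and $n\le2^n$, these bounds yield
\begin{equation}\label{C3}
\Big(\int_I\|\mathcal E_{n,i}\|_q^q\,\d t\Big)^{1/q}\le C^n\big(\eta\eta_1^{-a}+\omega(\eta_1)+\omega(\vv)+N^{-1}\eta^{-a}\big).
\end{equation}
This includes $n=N$, because $1\le2^NN^{-1}$.

(b) We estimate the initial values. At time $s$, with $F_0:=1$,
$$G_n=\sum_{l=1}^n(F_l-F_{l-1}\otimes\rho)\otimes\rho^{\otimes(n-l)}.$$
Let $\mu^{(l)}$ be the empirical measure of $x_l,\dots,x_N$. By symmetry, the convolution of $F_l-F_{l-1}\otimes\rho$ with $\chi_\eta$ in its last variable, evaluated at $(x_1,\dots,x_{l-1},y)$, equals
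$$\int\big(\chi_\eta*(\mu^{(l)}-\rho)\big)(y)\,F_N\,\d x_l\cdots\d x_N.$$
The total variation of $\mu^{(l)}-\mu^{(1)}$ is at most $2l/N$, and $\|\mu^{(1)}-\rho\|_*\le\beta$ a.e. on $\{F_N>0\}$. By \eqref{B1}, the last integral is bounded in absolute value by $C\eta^{-a}(\beta+l/N)F_{l-1}$. Hence
$$\|U_n(s)\|_q\le C^n\eta^{-a}\gamma.$$
Combining this with \eqref{C3} and the choice of $\eta,\eta_1$, we find $C_1\ge1$ such that
\begin{equation}\label{C4}
\|U_n(s)\|_q^q+\sum_{i\le n}\int_I\|\mathcal E_{n,i}\|_q^q\,\d t\le C_1^n\Omega(\gamma),\qquad1\le n\le N.
\end{equation}

(c) We now bound $\xi_t$ at fixed times. Put $B_n:=\|U_n\|_q^q$. Apply Lemma \ref{L2} to \eqref{C2} with $v=0$, and split $h=h^\ell+(h-h^\ell)$. By \eqref{A1}, \eqref{A2} and the symmetry of $U_{n+1}$,
$$B_n'+D(U_n)\le CnB_n+C_\ell nB_{n+1}+C\omega(\ell)^qD(U_{n+1})+C\sum_{i\le n}\|\mathcal E_{n,i}\|_q^q.$$
Let $\lambda_0:=1/(2C_1)$, and choose $\ell$ with $C\omega(\ell)^q\le\lambda_0/2$. Set
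$$\lambda(t):=\lambda_0-(C+C_\ell)(t-s),\qquad t_*:=t_0\wedge\frac{\lambda_0}{2(C+C_\ell)},\qquad t_1:=(s+t_*)\wedge T.$$
On $[s,t_1]$ we have $\lambda_0/2\le\lambda\le\lambda_0<1$. Multiply the last inequality by $\lambda^n$ and sum over $n$. The terms with $B_n$ and $B_{n+1}$ are absorbed by the derivative of $\lambda^n$. The terms with $D(U_{n+1})$ are absorbed by the left-hand side. So \eqref{C4} gives
$$\sum_{n\le N}\lambda(t)^nB_n(t)\le\Omega(\gamma),\qquad t\in[s,t_1].$$

By \eqref{B1} and exchangeability,
$$\E\xi_t^2\le\int\Gamma(x_1-x_2)\big(G_2-G_1\otimes\rho-\rho\otimes G_1\big)(t)+\frac CN.$$
Since $\Gamma$ is Lipschitz, replacing $G_1,G_2$ by $U_1,U_2$ changes the integral by at most $C\eta$. Thus, for a modulus $\Omega_1$,
\begin{equation}\label{C5}
\sup_{t\in[s,t_1]}\E\xi_t\le\Omega_1(\gamma).
\end{equation}

(d) Finally we prove a maximal inequality. For $r>0$, let $\tau:=\inf\{t\ge s:\xi_t\ge r\}$. This stopping time is symmetric in all particles. Put $\psi_t:=\Gamma*(\mu_t^N-\rho_t)$. By It\^o's formula, $\xi_t^2$ is a martingale plus the time integral of
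$$\frac2{N^2}\sum_{i\ne j}h^\vv(X_t^i-X_t^j)\cdot\nabla\psi_t(X_t^i)+2\langle\mu_t^N-\rho_t,\Delta\psi_t\rangle-2\langle\rho_t,(h*\rho_t)\cdot\nabla\psi_t\rangle+O(N^{-1}).$$
For $\eta_2\in(0,1]$, write $h^\vv=h^{\eta_2}+R$, so that $\|R\|_{-\theta,p}\le\omega(\vv)+\omega(\eta_2)$. By \eqref{B1}, the terms not containing $R$ are bounded by
$$C\big(\eta_2^{-a}+\|h*\rho_t\|_\infty\big)\xi_t+CN^{-1}.$$
The expectation on $\{t<\tau\}$ of the term containing $R$ is $\frac{2(N-1)}N\int R_{12}\cdot\Psi_tF_3^\tau(t)$, where
$$\Psi_t:=\frac1N\nabla\Gamma(x_1-x_2)+\frac{N-2}N\nabla\Gamma(x_1-x_3)-(\nabla\Gamma*\rho_t)(x_1)$$
is bounded in $C^1$. We estimate this expectation by \eqref{A3}, \eqref{A1} and case (ii) of Proposition \ref{P1}. With \eqref{C5}, we arrive at
$$r^2\,\P(\tau\le t_1)\le\E\xi_{\tau\wedge t_1}^2\le\beta^2+C\big(N^{-1}+\omega(\vv)+\omega(\eta_2)+\eta_2^{-a}\Omega_1(\gamma)\big).$$
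Take $\eta_2:=1\wedge\Omega_1(\gamma)^{1/(2a)}$. Then
$$\P\Big(\sup_{t\in[s,t_1]}\xi_t\ge r\Big)\le1\wedge\frac{\Omega(\gamma)}{r^2},\qquad r>0,$$
and integration in $r$ finishes the proof.
\end{proof}

\section{Proof of propagation of chaos}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
(a) We prove \eqref{LLN} and (3). By {\bf(B)}, condition \eqref{IN} holds at $s=0$ with $Q=M^q$. Let $Q_1,r_0,N_0$ be given by Proposition \ref{P1} for this $Q$ and $m=1$. We may assume $N\ge N_0$. Put
$$\tau_0:=\inf\{t\ge0:\xi_t\ge r_0\}.$$
Case (i) of Proposition \ref{P1} gives
\begin{equation}\label{D1}
\sup_{t\le T}\|F_n^{\tau_0}(t)\|_q^q+\int_0^TD(F_n^{\tau_0}(t))\,\d t\le Q_1^n,\qquad1\le n\le N.
\end{equation}
Let $t_*$ and $\Omega$ be given by Proposition \ref{P2} for $Q=2^qQ_1$. Define
$$s_j:=(jt_*)\wedge T,\qquad b_j:=\E\Big[\sup_{t\le s_j}\xi_t\Big].$$
By \eqref{B2}, $b_0\le C\alpha$.

Suppose that $s_j<T$ and $\sqrt{b_j}<r_0\wedge\frac12$. The event
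$$\mathcal A:=\Big\{\sup_{t\le s_j}\xi_t\le\sqrt{b_j}\Big\}$$
is symmetric in the particles and is determined by time $s_j$. It is contained in $\{s_j<\tau_0\}$, and $\P(\mathcal A^c)\le\sqrt{b_j}\le\frac12$. Under $\P(\cdot\,|\mathcal A)$, the system still solves \eqref{PS} after time $s_j$, and its marginals at time $s_j$ are at most $2F_n^{\tau_0}(s_j)$. By \eqref{D1}, Proposition \ref{P2} applies with $\beta=\sqrt{b_j}$. Since $\xi$ is bounded, we get
$$b_{j+1}\le C\sqrt{b_j}+\Omega\big(\sqrt{b_j}+N^{-1}+\vv\big).$$
After enlarging $C$, this also holds when $\sqrt{b_j}\ge r_0\wedge\frac12$. The number of steps needed to reach $T$ does not depend on $N$ or $\vv$. Therefore
\begin{equation}\label{D2}
\E\Big[\sup_{t\le T}\xi_t\Big]\le\Omega(\alpha)
\end{equation}
for some modulus $\Omega$. By \eqref{B2}, this proves \eqref{LLN} and (3).

(b) We prove the convergence of paths. Fix $m$, and put $Y:=(X^1,\dots,X^m)$ and $\bar b_t:=h*\rho_t$. For a smooth function $\varphi$ on $(\T^d)^m$, let
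$$\mathcal M_t^\varphi:=\varphi(Y_t)-\varphi(Y_0)-\int_0^t\Big(\Delta\varphi(Y_u)+\sum_{i\le m}\bar b_u(X_u^i)\cdot\nabla_i\varphi(Y_u)\Big)\d u.$$
Since $\bar b\in L^2([0,T];C(\T^d;\R^d))$, this is a bounded continuous functional of the path $Y$. We claim that, as $\alpha\to0$,
\begin{equation}\label{D3}
\sup_\tau|\E\mathcal M_\tau^\varphi|\to0,
\end{equation}
where $\tau\le T$ runs over the stopping times of the filtration of $Y$.

Let $r_0'$ be the threshold of Proposition \ref{P1} for $Q=M^q$ and the present $m$, and put $\tau_1:=\inf\{t:\xi_t\ge r_0'\}$. By \eqref{D2}, $\P(\tau_1\le T)\to0$. So we may replace $\tau$ in \eqref{D3} by $\tau\wedge\tau_1$. This stopping time is $m$-symmetric and falls under case (i) of Proposition \ref{P1}.

For $\eta\in(0,1]$, the difference between the drift of $X^i$ and $\bar b_t(X^i_t)$ is
$$\frac1N\sum_{j\ne i}(h^\vv-h^\eta)(X_t^i-X_t^j)+\big(h^\eta*(\mu_t^N-\rho_t)\big)(X_t^i)-\frac{h^\eta(0)}N+\big((h^\eta-h)*\rho_t\big)(X_t^i).$$
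We apply It\^o's formula, and estimate the first sum by \eqref{A3} and the bound \eqref{AP} for $F_{m+1}^{\tau\wedge\tau_1}$. This gives
$$|\E\mathcal M^\varphi_{\tau\wedge\tau_1}|\le C\big(\omega(\vv)+\omega(\eta)\big)+C_\eta\Big(\E\sup_{t\le T}\xi_t+N^{-1}\Big),$$
with constants depending on $\varphi$ and $m$ but not on $\tau$. Letting $\alpha\to0$ and then $\eta\to0$ proves \eqref{D3}.

Now let $\tau\le\tau'\le T$ be stopping times of $Y$, and let $\Theta\in[0,1]$ be determined by $Y$ up to time $\tau$. For $r\in(0,1)$, the time equal to $\tau'$ on $\{\Theta>r\}$ and to $\tau$ otherwise is a stopping time. Applying \eqref{D3} to it and to $\tau$, and integrating in $r$, we obtain
\begin{equation}\label{D4}
\sup_{\tau,\tau',\Theta}\big|\E[\Theta(\mathcal M_{\tau'}^\varphi-\mathcal M_\tau^\varphi)]\big|\to0.
\end{equation}
For $0\le\varphi\le1$, write
$$|\varphi(Y_{\tau'})-\varphi(Y_\tau)|^2=\varphi^2(Y_{\tau'})-\varphi^2(Y_\tau)-2\varphi(Y_\tau)\big(\varphi(Y_{\tau'})-\varphi(Y_\tau)\big).$$
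Then \eqref{D4}, applied to $\varphi^2$ and to $\varphi$, yields
$$\limsup_{\alpha\to0}\ \sup_{\tau\le\tau'\le\tau+\zeta}\E|\varphi(Y_{\tau'})-\varphi(Y_\tau)|^2\le C\sqrt\zeta,\qquad\zeta\in(0,1).$$
This is Aldous' tightness criterion \cite{Ald}. As the paths are continuous, the laws of $Y$ are tight in the space of continuous paths.

By \eqref{D4}, every $\mathcal M^\varphi$ is a martingale under any limit law, and the initial law of the limit is $\rho_0^{\otimes m}$. Since $\int_0^T\|\bar b_t\|_\infty^2\,\d t<\infty$, Girsanov's theorem shows that this martingale problem has a unique solution. It is $\mathbf P^{\otimes m}$, where $\mathbf P$ is the law of the solution of
$$\d X_t=\bar b_t(X_t)\,\d t+\sqrt2\,\d W_t$$
with initial density $\rho_0$. Hence the law of $Y$ converges to $\mathbf P^{\otimes m}$.

Applying this together with \eqref{LLN} to independent initial values, we see that $\mathbf P$ has marginals $\rho_t$. So it is the law of a regular solution of \eqref{E0}. By Lemma \ref{L3}, any regular solution has drift $\bar b$, and hence law $\mathbf P$. This proves (1).

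(c) We prove \eqref{TV}. Put $u:=F_m^{\tau_0}$. We have $\|F_m(t)-u(t)\|_1\le\P(\tau_0\le T)\to0$. So by (b) and \eqref{D1}, $u(t)\to\rho_t^{\otimes m}$ weakly in $L^q$ for every $t$.

Mollification at scale $\eta$ changes $u(t)$ in $L^q$ by at most $C\eta^\theta\sum_j[u(t)]_j$, and it is a compact operator on $L^q$. By \eqref{A1} and \eqref{D1}, it follows that $u\to\rho^{\otimes m}$ strongly in $L^q([0,T]\times(\T^d)^m)$.

Inequality \eqref{HI} is valid for every $\ell$ with $L=L_\ell$. Together with \eqref{D1}, it gives
$$\|u(t)\|_q^q\le\|u(s)\|_q^q+C_\ell(t-s)+C\vartheta_\ell^q,\qquad0\le s\le t\le T,$$
with constants depending on $m$. Fix $t>0$ and average over $s\in[t-\zeta,t]$. Then let $\alpha\to0$, $\zeta\to0$ and $\ell\to0$, in this order. Since $\rho\in C([0,T];L^q)$, we get
$$\limsup_{\alpha\to0}\|u(t)\|_q\le\|\rho_t^{\otimes m}\|_q.$$
By uniform convexity, $u(t)\to\rho_t^{\otimes m}$ in $L^q$, which implies \eqref{TV}.

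(d) Let $\div h=0$. Then the drift of \eqref{PS} is divergence-free, and the entropy $\int F_N\log F_N$ is dissipated at the rate of the Fisher information. The log-Sobolev constant of $(\T^d)^N$ does not depend on $N$. So for some $c>0$,
$$\int F_N(t)\log F_N(t)\le\e^{-2ct}N\log M.$$
By superadditivity of the entropy and Pinsker's inequality, $\|F_2(t)-1\|_1\le C\e^{-ct}$. Hence
$$\E\|\mu_t^N-1\|_*^2\le C(\e^{-ct}+N^{-1}).$$
The energy identity for \eqref{FP} gives $\|\rho_t-1\|_2\le C\e^{-4\pi^2t}$. We use these two bounds for $t\ge T$, and \eqref{D2} for $t\le T$. Letting $\alpha\to0$ and then $T\to\infty$ proves (4).
\end{proof}

\section{Proof of sharpness}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Both kernels below are shear flows: they point in one coordinate direction and depend only on other coordinates. So they are divergence-free. The coordinates on which they depend evolve as free Brownian motions, both in \eqref{E0} and in \eqref{PS}. This determines the drift of \eqref{E0}, and gives the uniqueness in (1). We write $\mathbf e_l$ for the $l$-th unit vector, and $X^{i,l}$ for the $l$-th coordinate of $X^i$.

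(a) Let $d\ge3$ and $\delta>2-\frac2k$. Take
$$h(x):=\delta_0(x_1,x_2)\,\mathbf e_3,\qquad\rho_0(x):=1+\cos(2\pi x_3),$$
where $\delta_0$ is the Dirac mass on $\T^2$. The kernel of $(1-\Delta)^{-\delta/2}$ on $\T^2$ has a singularity of order $|x|^{\delta-2}$ if $\delta<2$, is logarithmic if $\delta=2$, and is bounded if $\delta>2$. So it lies in $L^k$, and $h\in W^{-\delta,k}$.

In \eqref{E0}, the first two coordinates remain uniformly distributed. Hence $h*\rho_t=\mathbf e_3$ and
$$\rho_t(x)=1+\e^{-4\pi^2t}\cos\big(2\pi(x_3-t)\big).$$

Let $\pi(\vv)$ be the probability that the first two coordinates of $X^1-X^2$ come within distance $\vv$ of $0\in\T^2$ during $[0,T]$. Points are polar for planar Brownian motion, so $\pi(\vv)\downarrow0$ as $\vv\downarrow0$. Choose $\bar\vv_N$ with $N\pi(\bar\vv_N)\to0$.

If $\vv_N\le\bar\vv_N$, the drift of $X^1$ vanishes on $[0,T]$ with probability at least $1-N\pi(\bar\vv_N)$. Therefore
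$$F_1(t)\to1+\e^{-4\pi^2t}\cos(2\pi x_3)\quad\text{in }L^1.$$
This limit differs from $\rho_t$ whenever $t\notin\mathbb Z$.

(b) Let $\delta>1$. Take
$$h(x):=\phi(x_1)\,\mathbf e_2,\qquad\phi(y):=\sum_{n\ge1}2^n\cos(2^{n+1}\pi y),\qquad\rho_0:=1.$$
The Fourier series of $(1-\Delta)^{-\delta/2}h$ converges absolutely, so $h\in W^{-\delta,k}$ for all $k$. Since $h*1=0$, the solution of \eqref{E0} is a stationary Brownian motion.

Write $h^\vv=\psi_\vv''(x_1)\,\mathbf e_2$, with $\psi_\vv$ periodic and of mean zero. The Fourier series shows that $\sup_\vv\|\psi_\vv\|_\infty<\infty$, and that $\|\psi_\vv'\|_2\to\infty$ as $\vv\to0$. Choose $\bar\vv_N$ such that $\|\psi_\vv'\|_2\ge N^2$ for all $\vv\le\bar\vv_N$.

Apply It\^o's formula to $\psi_\vv(X^{1,1}-X^{j,1})$ for each $j\ge2$. It shows that the displacement of $X^{1,2}$, lifted to $\R$, is a continuous martingale $\mathcal N$ plus a process bounded uniformly in $N$ and $\vv$. Keeping only the contribution of the Brownian motion $W^2$ to the quadratic variation, we have
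$$\langle\mathcal N\rangle_T\ge\frac{V}{2N^2},\qquad V:=\int_0^T\psi_\vv'(X_t^{1,1}-X_t^{2,1})^2\,\d t.$$

The process $X^{1,1}-X^{2,1}$ is a stationary Brownian motion on $\T^1$, whose transition density is at most $C(1+t^{-1/2})$. So
$$\E V=T\|\psi_\vv'\|_2^2,\qquad\E V^2\le C\|\psi_\vv'\|_2^4.$$
By the Paley-Zygmund inequality, there is $c>0$ such that
$$\P\big(\langle\mathcal N\rangle_T\ge TN^2/4\big)\ge c,\qquad\vv\le\bar\vv_N.$$
Representing $\mathcal N$ as a time-changed Brownian motion, we conclude that
$$\liminf_{N\to\infty}\P\Big(\sup_{t\le T}|\mathcal N_t|>L\Big)\ge c\qquad\text{for every }L>0.$$
The supremum of the lifted displacement is a continuous function on $C([0,T];\T^d)$. Hence the laws of $X^1$ are not tight, and in particular they do not converge to $\mathbf P$.
\end{proof}

\end{document}
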